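\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\A}{\mathfrak{A}}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\Cc}{\mathfrak{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Oi}{\mathcal{O}_\infty}
\newcommand{\kk}{\mathit{KK}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\AInn}{AInn}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Prim}{Prim}
\newcommand{\CInn}{\overline{\Inn}}

\theoremstyle{plain}
\newtheorem{theor}{Theorem}[section]
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{propo}[theor]{Proposition}
\newtheorem{corol}[theor]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theor]{Definition}
\newtheorem{assumption}[theor]{Assumption}
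\newtheorem{remar}[theor]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Automatic continuity and rigidity]{Automatic continuity and rigidity for automorphism groups of Cuntz-Krieger algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every homomorphism from the automorphism group of a purely infinite Cuntz-Krieger algebra, or of its stabilization, into a separable topological group is shown to be continuous. There is no restriction on the ideal lattice. The same holds for every separable $\Oi$-stable $C^*$-algebra whose asymptotically inner automorphisms have countable index, and hence for $\mathcal{O}_2$, $\Oi$ and all UCT Kirchberg algebras with finitely generated $K$-theory.

As an application, every abstract isomorphism between the automorphism groups of two unital, separable, nuclear, $\Oi$-stable $C^*$-algebras with finitely many ideals is implemented by the sum of an isomorphism and an anti-isomorphism. In particular, the abstract group $\Aut(\mathcal{O}_A)$ is a complete invariant for purely infinite Cuntz-Krieger algebras.
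\end{abstract}
\maketitle

The automorphisms of a separable $C^*$-algebra $\A$ form a Polish group under pointwise norm convergence. Classification theory approaches this group through the extension
$$\{1\}\longrightarrow \CInn_0(\A)\longrightarrow\Aut(\A)\longrightarrow\Aut(\A)/\CInn_0(\A)\longrightarrow\{1\},$$
where $\CInn_0(\A)$ is the closure of the automorphisms given by unitaries connected to $1$. For purely infinite Cuntz-Krieger algebras, much is known about the quotient. Kirchberg's theorem (\cite{kirchberg}, \cite{gabe}) relates it to ideal-related $\kk$-theory. Eilers, Restorff and Ruiz (\cite{err}) computed it by $K$-theory with coefficients for stabilized algebras with one non-trivial ideal, and isomorphisms of $K$-theoretical invariants have since been lifted for all ideal lattices (\cite{bm}, \cite{errs}). This quotient is only a countable group, however, and its definition refers to the topology. The same reference is made in what is known about the kernel, such as the topological simplicity theorem of Elliott and R\o rdam (\cite{er}). One may therefore ask whether automorphisms have multiplicative invariants which $K$-theory misses because they are discontinuous, and how much of $\A$ is remembered by the group $\Aut(\A)$ alone.

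We answer both questions for all purely infinite Cuntz-Krieger algebras. First, \emph{every homomorphism from $\Aut(\A)$ into a separable topological group is continuous}, both for these algebras and for their stabilizations. So the group has exactly one Polish group topology, and every homomorphism into a countable group factors through the quotient above. In particular, the $K$-theoretical group of \cite{err} is the largest countable quotient of the abstract group $\Aut(\A)$. Second, \emph{the abstract group $\Aut(\mathcal{O}_A)$ determines $\mathcal{O}_A$ up to isomorphism}, and all isomorphisms between such groups are spatial. The first result is proved for all separable $\Oi$-stable algebras whose asymptotically inner automorphisms have countable index. The second is proved, up to passing to the opposite of a direct summand, for all unital, separable, nuclear, $\Oi$-stable algebras with finitely many ideals, with no use of the UCT.

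Automatic continuity of $\Aut(\A)$ is known when $\A=C(X)$ and $X$ is the Cantor set or a compact manifold (\cite{rs}, \cite{mann}). For the compact operators it follows from Tsankov's theorem on the unitary group (\cite{tsankov}), which builds on \cite{bbm}. It fails for matrix algebras (\cite{kallman}), and we know of no earlier instance in which $\A$ is simple and not of type I. The criterion of ample generics from \cite{kr} is not available, since conjugacy classes in $\Aut(\mathcal{O}_2)$ and $\Aut(\Oi)$ are meagre (\cite{klp}). The closest earlier work is that of Chand and Robert (\cite{cr}) on groups of unitaries in the norm topology, where the target is required to have a bi-invariant metric. Our second result is a noncommutative analogue of Whittaker's theorem on homeomorphism groups (\cite{whittaker}). It was known that unital UCT Kirchberg algebras are determined by their unitary groups (\cite{abg}), and that simple Cuntz-Krieger algebras are determined by the homotopy groups of their automorphism groups (\cite{ms}).

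For a manifold, one cuts a homeomorphism near the identity into pieces with small support. Our substitute for this is a factorization of a whole sequence of automorphisms at once. We write $\A$ as a tensor product with infinitely many copies of $\Oi$ and store the sequence in just two automorphisms. Each term is then recovered, up to an error which is small in norm, by a word of fixed length in these two and in automorphisms of the far-out copies of $\Oi$. Pure infiniteness provides the room for this, and the method says nothing about stably finite algebras.

Section~1 contains the definitions and a lemma on wreath products. Section~2 treats unitary groups in the norm topology, which takes care of the errors. The factorization is carried out in Section~3, and the main theorem, Theorem~\ref{thm:main}, is deduced in Section~4. Section~5 shows how to recover an algebra from its inner automorphisms. In Section~6 we bring in Kirchberg's theorem and obtain the results on Cuntz-Krieger algebras.

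\section{Large sets and asymptotically inner automorphisms}

In this section we fix notation and prove three preparatory lemmas. We let $\N=\{1,2,\dots\}$ and $[a,b]=\ad(a)(b)=ab-ba$. All $C^*$-algebras are nonzero. We write $U(\A)$ for the group of unitaries of the multiplier algebra $\mathcal{M}(\A)$ which lie in $1+\A$, with the norm topology. If $\A$ is unital, this is the usual unitary group. Its identity component is $U_0(\A)$, and $\Inn_0(\A)=\{\Ad u:u\in U_0(\A)\}$. If $\A$ is separable, then $U(\A)/U_0(\A)$ is countable.

\begin{defin}[cf.\ \cite{rs}]
A subset $W$ of a group $G$ is \textbf{large} if $1\in W=W^{-1}$ and countably many left translates of $W$ cover $G$. A topological group is \textbf{Steinhaus} if there is $c\in\N$ such that $W^c$ is a neighbourhood of $1$ for every large set $W$.
\end{defin}

The next lemma is due to Rosendal and Solecki (\cite{rs}).

\begin{lemma}\label{l:large}
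Let $\pi\colon G\to H$ be a group homomorphism.
\begin{enumerate}
\item If $W\subseteq H$ is large, then $\pi^{-1}(W^2)$ is large.
\item If $H$ is a separable topological group, $O\subseteq H$ is a neighbourhood of $1$, and $c\in\N$, then $\pi(W^c)\subseteq O$ for some large $W\subseteq G$. In particular, $\pi$ is then continuous if $G$ is Steinhaus.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $g\in\pi^{-1}(hW)$, then $\pi^{-1}(hW)\subseteq g\,\pi^{-1}(W^2)$.

(2) Choose a symmetric neighbourhood $O_0$ of $1$ with $O_0^{2c}\subseteq O$. It is large because $H$ is separable. Take $W=\pi^{-1}(O_0^2)$.
\end{proof}

We use the theorem that the group $\Sym(\N)$ of all permutations of $\N$ is Steinhaus (\cite[Section~6]{kr}, see also \cite{rs}). Explicitly, there is $c_0\in\N$ such that for every large $W\subseteq\Sym(\N)$, the set $W^{c_0}$ contains the pointwise stabilizer of some finite set. The diagonal argument in the next proof goes back to \cite{dnt}.

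\begin{lemma}\label{l:wreath}
There is $c_1\in\N$ with the following property. If $K$ is any group and $W\subseteq K^{\N}\rtimes\Sym(\N)$ is large, then for some $r$ the set $W^{c_1}$ contains every element of $K^\N$ whose first $r$ coordinates are trivial.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:large}, $W^2\cap\Sym(\N)$ is large in $\Sym(\N)$. Hence $\Sym(M)\subseteq W^{2c_0}$ for some $M=\{r+1,r+2,\dots\}$. Similarly, $K^\N=\bigcup_{i\in\N}g_iW'$, where $W'=W^2\cap K^\N$ and $g_i\in K^\N$. Partition $M$ into infinite sets $M_1,M_2,\dots$.

For some $i$, the projection onto $K^{M_i}$ maps $g_iW'$ onto $K^{M_i}$. Otherwise we could choose an element outside the image for every $i$ and assemble these into an element of $K^\N$ lying in no $g_iW'$. For this $i$, also $W'$ projects onto $K^{M_i}$.

Identify $M_i$ with $\Z$ and let $s\in\Sym(M_i)$ be the shift. Given $a\in K^{M_i}$, the equations $a_j=b_jb_{j-1}^{-1}$, $j\in\Z$, can be solved recursively in both directions. Choose $b\in W'$ with these coordinates on $M_i$. Then $a=bsb^{-1}s^{-1}$, so $K^{M_i}\subseteq W^{4+4c_0}$. Some element of $\Sym(M)$ interchanges $M_i$ and $M\setminus M_i$, so $K^{M\setminus M_i}\subseteq W^{4+8c_0}$. Thus $c_1=8+12c_0$ works.
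\end{proof}

\begin{defin}
Let $\A$ be separable. Let $\mathcal{P}(\A)$ be the group of norm-continuous paths $u\colon[0,\infty)\to U(\A)$ with $u_0=1$ such that $\Ad u_t$ converges in $\Aut(\A)$ as $t\to\infty$. The limit is called the \textbf{endpoint} of $u$. The endpoints form the group $\AInn(\A)$ of \textbf{asymptotically inner} automorphisms.

Let $F\subseteq\A+\C1$ be finite and let $\delta>0$. A path $u\in\mathcal{P}(\A)$ is \textbf{$(F,\delta)$-central} if $\sup_t\|[u_t,a]\|<\delta$ for all $a\in F$. The set of endpoints of such paths is denoted by $V(F,\delta)$.
\end{defin}

\begin{lemma}\label{l:paths}
Let $\A$, $F$ and $\delta$ be as above.
\begin{enumerate}
\item If $u\in\mathcal{P}(\A)$, then the paths $t\mapsto u_T^*u_{T+t}$ and $t\mapsto u_{T+t}u_T^*$ are $(F,\delta)$-central for all sufficiently large $T$. In particular, $\AInn(\A)=\Inn_0(\A)V(F,\delta)$.
\item If $\AInn(\A)$ has countable index in $\Aut(\A)$, then $V(F,\delta)$ is a neighbourhood of the identity.
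\end{enumerate}
\end{lemma}

\begin{proof}
(1) This holds because $\Ad u_t$ converges in the topological group $\Aut(\A)$.

(2) The map $u\mapsto(u,\Ad u)$ identifies $\mathcal{P}(\A)$ with a closed subgroup of
$$C([0,\infty),U(\A))\times C([0,\infty],\Aut(\A)),$$
where both factors have the compact-open topology. So $\mathcal{P}(\A)$ is a Polish group, the endpoint map $\varepsilon$ is a continuous homomorphism, and the $(F,\delta)$-central paths form a neighbourhood of $1$. Choose a symmetric open neighbourhood $O$ of $1$ such that $O^2$ consists of $(F,\delta)$-central paths. Countably many translates of $O$ cover $\mathcal{P}(\A)$, so countably many translates of $\varepsilon(O)$ cover $\Aut(\A)$. Thus $\varepsilon(O)$ is non-meagre. It is analytic and hence has the Baire property. By Pettis' theorem (\cite[9.9]{kechris}), $\varepsilon(O)^2\subseteq V(F,\delta)$ is a neighbourhood of the identity.
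\end{proof}

\section{Unitary groups of properly infinite algebras}

In this section we show that the unitary group of a properly infinite $C^*$-algebra is Steinhaus in the norm topology. For the bounded operators on a Hilbert space this is proved in \cite{tsankov}. We need two facts about Banach spaces. The surjective bounded operators form an open set. Also, a continuously differentiable map with surjective derivative at a point takes neighbourhoods of that point to neighbourhoods of its image (Graves' theorem, \cite{graves}).

\begin{assumption}
In this section $\B$ is a unital $C^*$-algebra, not necessarily separable, which contains two isometries with orthogonal ranges. We fix isometries $s_1,s_2,\dots\in\B$ with mutually orthogonal ranges.
\end{assumption}

The first assertion of the following lemma is due to Pop (\cite{pop}). For the rest, compare \cite{cr}.

\begin{lemma}\label{l:comm}
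The algebra $\B$ is spanned by commutators. For $v=(v_1,\dots,v_4)\in U(\B)^4$, define $T_v\colon\B^4\to\B$ by $T_v(x)=\sum_j(x_j-v_jx_jv_j^*)$.
\begin{enumerate}
\item There are $v$ arbitrarily close to $(1,1,1,1)$ such that $T_v$ is surjective.
\item If $T_v$ is surjective and $\eta>0$, then the products $\prod_{j=1}^4u_jv_ju_j^*v_j^*$, with $u_j\in U(\B)$ and $\|u_j-1\|<\eta$, form a neighbourhood of $1$ in $U(\B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $\lambda(y)=s_1ys_1^*+s_2ys_2^*$ is contractive, so $2-\lambda$ is invertible. Since $[s_1^*,s_1y]+[s_2^*,s_2y]=2y-\lambda(y)$, we have $\B=\sum_{j=1}^4[h_j,\B]$, where the $h_j$ are the real and imaginary parts of $s_1$ and $s_2$.

(1) Let $v_j=\exp(i\tau h_j)$ and $\varphi(z)=(e^z-1)/z$. Then $\Ad v_j-\id=i\tau\ad(h_j)\circ\varphi(i\tau\ad h_j)$. For small $\tau>0$ the last factor is invertible, so the range of $\id-\Ad v_j$ is $[h_j,\B]$.

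(2) Since $T_v$ preserves adjoints, it maps the skew-adjoint part of $\B^4$ onto that of $\B$. On this part it is the derivative at $0$ of $x\mapsto\log\prod_je^{x_j}v_je^{-x_j}v_j^*$. Apply Graves' theorem.
\end{proof}

\begin{propo}\label{p:unitary}
There is $c_2\in\N$, independent of $\B$, such that $W^{c_2}$ is a neighbourhood of $1$ for every large $W\subseteq U(\B)$.
\end{propo}

\begin{proof}
For an isometry $t$, let $\mu_t(u)=tut^*+1-tt^*$. Let $P$ be the group of sequences $p=(p_i)$ in $U(\B)$ converging to $1$, and define a homomorphism $\rho\colon P\to U(\B)$ by $\rho(p)=1+\sum_is_i(p_i-1)s_i^*$. The first two claims adapt an argument from \cite{rs}.

\emph{Claim 1:} For every isometry $t$ there is $i$ such that, whenever $u\in U(\B)$ and $\|u-1\|<1/i$, some $p\in P$ satisfies $p_i=u$ and $\mu_t\rho(p)\in W^4$.

Write $P=\bigcup_{i\in\N}g_iW'$ with $W'=(\mu_t\rho)^{-1}(W^2)$. Suppose that for each $i$ some $u_i$ with $\|u_i-1\|<1/i$ is not the $i$th entry of an element of $g_iW'$. Then $(u_i)\in P$ lies in no $g_iW'$, which is impossible. So for some $i$, given $u$ as in the claim, there are $w_0,w\in W'$ such that $g_iw_0$ and $g_iw$ have $i$th entries $1$ and $u$. Take $p=w_0^{-1}w$.

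\emph{Claim 2:} There is an isometry $t$ such that $\mu_t(u)\in W^{64}$ for all $u$ close to $1$.

Let $i$ be given by Claim~1 for the isometry $1$, let $j$ be given by Claim~1 for $s_i$, and put $t=s_is_j$. For $u,v$ close to $1$, choose $\tilde u=\rho(p)\in W^4$ with $p_i=\mu_{s_j}(u)$, and $\tilde v=\mu_{s_i}\rho(p')\in W^4$ with $p'_j=v$. Then
$$\tilde u\tilde v\tilde u^*\tilde v^*=\mu_{s_i}\bigl(\mu_{s_j}(u)\,\rho(p')\,\mu_{s_j}(u)^*\rho(p')^*\bigr)=\mu_t(uvu^*v^*).$$
So $\mu_t(uvu^*v^*)\in W^{16}$, and the claim follows from Lemma~\ref{l:comm}.

Now put $q=tt^*$ and $z=t(1-q)$, so that $z^*z=1-q$ and $zz^*\le q$. For small $\tau>0$ and each cube root of unity $\omega$, let $g_\omega=\exp(\tau(\omega z^*-\bar\omega z))$. Then $g_\omega q=d+\omega\sin(\tau)z^*$, where $d=q-(1-\cos\tau)zz^*$ is invertible in $q\B q$. For $x\in q\B q$,
$$g_\omega xg_\omega^*=dxd+\sin^2(\tau)\,z^*xz+\omega\sin(\tau)\,z^*xd+\bar\omega\sin(\tau)\,dxz.$$
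Taking linear combinations over $\omega$, we see that the range of
\begin{equation}\label{eq:span}
(q\B q)^4\to\B,\qquad (x_0,(x_\omega))\mapsto x_0+\sum_\omega g_\omega x_\omega g_\omega^*
\end{equation}
contains $q\B q$, $(1-q)\B q$, $q\B(1-q)$ and $(1-q)\B(1-q)$. So this map is surjective.

By the Baire category theorem, $W$ is somewhere dense, so $W^2$ is dense in a neighbourhood of $1$. For $\tau$ small enough we may therefore replace the $g_\omega$ by nearby elements of $W^2$, keeping \eqref{eq:span} surjective. By Graves' theorem, the products $e^{x_0}\prod_\omega g_\omega e^{x_\omega}g_\omega^*$ with small skew-adjoint $x_0,x_\omega\in q\B q$ form a neighbourhood of $1$. By Claim~2 they lie in $W^{268}$.
\end{proof}

\section{Factorization of a sequence}

In this section we prove the factorization theorem on which the main result rests. We use that $\Oi$ is isomorphic to its infinite tensor power (see \cite{rordam}).

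\begin{assumption}\label{a:tensor}
In this section $\A$ is a separable $C^*$-algebra with $\A\cong\A\otimes\Oi$. We fix a decomposition
$$\A=\A_0\otimes\Oi\otimes\Oi\otimes\cdots$$
and regard $\A_k=\A_0\otimes\Oi^{\otimes k}$ as a subalgebra of $\A$. The group $\Aut(\Oi)^\N\rtimes\Sym(\N)$ acts on $\A$ through the copies of $\Oi$. We let $\Gamma_r\subseteq\Aut(\A)$ consist of those elements of $\Aut(\Oi)^\N$ which are trivial on the first $r$ copies.
\end{assumption}

The next lemma stores finitely many long chains of unitaries in a single unitary. Spreading a chain over orthogonal projections and shifting them is a familiar device from estimates of exponential length, cf.\ \cite{phillips}. The finite group $H$ will account for automorphisms chosen at earlier stages of an induction.

\begin{lemma}\label{l:round}
Let $\Cc$ be a $C^*$-algebra, $H\subseteq\Aut(\Cc)$ a finite subgroup, $I$ a finite set, and $\delta>0$. For each $\iota\in I$ let there be given $\sigma_\iota\in H$, $\gamma_\iota\in\Aut(\Cc)$, a projection $p_\iota\in\Oi\setminus\{0,1\}$, and unitaries $d_{\iota,0},\dots,d_{\iota,L}\in U(\Cc)$ with $d_{\iota,L}=1$ and $\|d_{\iota,l}-d_{\iota,l-1}\|\le\delta$ for $1\le l\le L$. Then there are $v\in U(\Cc\otimes\Oi)$, a finite subgroup $H'\subseteq\Aut(\Oi)$, and automorphisms $\sigma'_\iota\in H'$, $\gamma'_\iota\in\Aut(\Oi)$ such that:
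\begin{enumerate}
\item $v=1+\sum_\omega(b_\omega-1)\otimes f_\omega$, where the $f_\omega$ are finitely many mutually orthogonal projections and each $b_\omega$ has the form $h\gamma_\iota^{-1}(d_{\iota,l})$ with $h\in H$;
\item for every $\iota\in I$,
$$\bigl\|(\gamma_\iota\otimes\gamma'_\iota)\bigl(v\cdot(\sigma_\iota\otimes\sigma'_\iota)(v^*)\bigr)-\bigl(1+(d_{\iota,0}-1)\otimes p_\iota\bigr)\bigr\|\le\delta.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Omega=H\times I\times\{0,\dots,L\}$, and choose distinct canonical generators $s_\omega$, $\omega\in\Omega$, of $\Oi$. For $\omega=(h,\iota,l)$ put $p_\omega=p_\iota$, $f_\omega=s_\omega p_\omega s_\omega^*$ and $b_\omega=h\gamma_\iota^{-1}(d_{\iota,l})$. Define $v$ by (1), and call $b_\omega$ its entry at $\omega$.

The permutations $\pi$ of $\Omega$ which preserve the middle coordinate have the unitary representation
$$\pi\mapsto\sum_\omega s_{\pi(\omega)}p_\omega s_\omega^*+1-\sum_\omega f_\omega.$$
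So they act on $\Oi$ with $\pi(f_\omega)=f_{\pi(\omega)}$. Let $H'$ be the resulting group of automorphisms. For $g\in H$, let $\lambda_g$ be the permutation $(h,\iota,l)\mapsto(gh,\iota,l)$. Then $(g\otimes\lambda_g)(v)=v$. Let $\kappa_\iota$ send $(\id,\iota,l)$ to $(\id,\iota,l+1)$, with $l$ taken modulo $L+1$, and fix all other points. With $\sigma'_\iota=\kappa_\iota\lambda_{\sigma_\iota}$ we have
$$v\cdot(\sigma_\iota\otimes\sigma'_\iota)(v^*)=v\cdot(\id\otimes\kappa_\iota)(v^*).$$
The entry of this unitary at $(\id,\iota,0)$ is $\gamma_\iota^{-1}(d_{\iota,0})$. For $l\geq1$ its entry at $(\id,\iota,l)$ is $\gamma_\iota^{-1}(d_{\iota,l}d_{\iota,l-1}^*)$, which is within $\delta$ of $1$. All other entries are $1$. Finally, $f_{(\id,\iota,0)}$ and $p_\iota$ are equivalent and different from $0$ and $1$, so they are unitarily equivalent in $\Oi$ (\cite{cuntzK}). An inner automorphism $\gamma_\iota'$ taking the former to the latter gives (2).
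\end{proof}

The following theorem is in the spirit of Galvin's theorem that every sequence of permutations lies in a group with two generators (\cite{galvin}). Its proof alternates between left and right as in Elliott's intertwining argument.

\begin{theor}\label{t:factor}
Let $S\subseteq\Aut(\A)$ be a set which meets every $V(F,\delta)$. Then there are $\theta_1,\theta_2\in\Aut(\A)$, a sequence $(\alpha_m)$ in $S$, and unitaries $w_m\in U(\A)$ with $\|w_m-1\|\to0$, such that each $\Ad(w_m)\circ\alpha_m$ is a product of four automorphisms of the form
\begin{equation}\label{eq:word}
\gamma\,\theta_\nu\,\sigma\,\theta_\nu^{-1}\sigma^{-1}\gamma^{-1},\qquad\gamma,\sigma\in\Gamma_m,\quad\nu\in\{1,2\}.
\end{equation}
\end{theor}

\begin{proof}
Put $\delta_n=2^{-n}$. Fix projections $p_1,p_2\in\Oi\setminus\{0,1\}$ with sum $1$, and contractions $a_1,a_2,\dots$ in $\bigcup_k\A_k$ which are dense in the unit ball of $\A$.

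Call a path in $\mathcal{P}(\A)$ \emph{local} if each of its bounded initial segments lies in some $U(\A_k)$. Every element of $V(F,\delta)$ is the endpoint of a local $(F,\delta)$-central path. Indeed, $\bigcup_kU(\A_k)$ is dense in $U(\A)$. So we can approximate a given path at the points of a fine partition of $[0,\infty)$ and interpolate by short exponential arcs, with an error which is uniformly small and tends to $0$ at infinity.

\emph{Step 1: Notation.} The construction proceeds in rounds. Round $n$ produces $\alpha_n\in S$, an integer $k_n>\max(n,k_{n-1})$ (where $k_0=0$), a unitary $v_n\in U(\A_{k_n})$, and a finite subgroup $H_n\subseteq\Aut(\Oi)$. For $m\in\N$ and $\iota=(m,i)$ with $i\in\{1,2\}$, it also produces
$$x_{m,n}\in U(\A_{k_n}),\qquad\sigma_{\iota,n}\in H_n,\qquad\gamma_{\iota,n}\in\Aut(\Oi),$$
all of which are trivial when $m>n$. Automorphisms of $\Oi$ from round $n$ act on $\A$ through the $k_n$th copy of $\Oi$. We collect rounds of equal parity by writing
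$$\bar\gamma_{\iota,n}=\gamma_{\iota,n}\gamma_{\iota,n-2}\cdots,\qquad\bar\sigma_{\iota,n}=\sigma_{\iota,n}\sigma_{\iota,n-2}\cdots,\qquad\bar H_n=H_nH_{n-2}\cdots.$$
These are trivial for $n\le0$, and $\bar H_n$ is a finite group. For $\iota=(m,i)$ put
$$y_{m,n,2i-1}=\bar\gamma_{\iota,n}(v_n),\qquad y_{m,n,2i}=\bar\gamma_{\iota,n}\bar\sigma_{\iota,n}(v_n^*).$$
Let $\mathcal{Y}_n$ be the set of all $x_{m,n}$ and $y_{m,n,j}$. It is finite and contains $v_n$. Finally, define the finite sets
\begin{align*}
E_n&=\{a_1,\dots,a_n\}\cup\mathcal{Y}_1\cup\dots\cup\mathcal{Y}_{n-2},\\
\Theta_n&=\{\bar\gamma_{\iota,n-2}\,h\,\bar\gamma_{\iota',n-2}^{-1}:\iota,\iota'\in\N\times\{1,2\},\ h\in\bar H_{n-2}\},\\
F_n&=\{\varphi(z):\varphi\in\Theta_n,\ z\in E_n\}.
\end{align*}
Note that $\id\in\Theta_n=\Theta_n^{-1}$, and that $F_n$ depends only on the rounds up to $n-2$.

\emph{Step 2: Round $n$.} At the start of this round we have, for each $m<n$, a local $(F_n,\delta_n)$-central path $u^{m,n}$. Choose $\alpha_n\in S\cap V(F_n,\delta_n)$ and a local $(F_n,\delta_n)$-central path $u^{n,n}$ with endpoint $\alpha_n$. The set $F_{n+1}$ is already determined. For $m\le n$ put
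\begin{equation}\label{eq:cut}
x_{m,n}=u^{m,n}_T,\qquad
u^{m,n+1}_t=\begin{cases}x_{m,n}^*\,u^{m,n}_{T+t}&\text{if $n$ is odd,}\\ u^{m,n}_{T+t}\,x_{m,n}^*&\text{if $n$ is even,}\end{cases}
\end{equation}
where $T$ is chosen by Lemma~\ref{l:paths}(1) so that these local paths are $(F_{n+1},\delta_{n+1})$-central.

Choose $k_n>\max(n,k_{n-1})$ so that $E_n$ and the segments $u^{m,n}([0,T])$, $m\le n$, lie in $\A_{k_n-1}+\C1$. Apply Lemma~\ref{l:round} with $\Cc=\A_{k_n-1}$, $H=\bar H_{n-2}$, $I=\{1,\dots,n\}\times\{1,2\}$ and $\delta=\delta_n$. For $\iota=(m,i)\in I$, the data are
$$\sigma_\iota=\bar\sigma_{\iota,n-2},\qquad\gamma_\iota=\bar\gamma_{\iota,n-2},\qquad p_\iota=p_i,\qquad d_{\iota,l}=u^{m,n}_{T(1-l/L)},$$
with $L$ sufficiently large. Let $v_n$, $H_n$, $\sigma_{\iota,n}$, $\gamma_{\iota,n}$ be the resulting $v$, $H'$, $\sigma_\iota'$, $\gamma_\iota'$. This completes the round.

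\emph{Step 3: Two estimates.} The unitaries $1+(x_{m,n}-1)\otimes p_i$, $i=1,2$, have product $x_{m,n}$. So Lemma~\ref{l:round}(2) gives
\begin{equation}\label{eq:prod}
\|y_{m,n,1}\,y_{m,n,2}\,y_{m,n,3}\,y_{m,n,4}-x_{m,n}\|\le2\delta_n
\end{equation}
for $m\le n$, and for $m>n$ the left-hand side is zero. Next,
\begin{equation}\label{eq:central}
\|[y,z]\|\le\delta_n\qquad\text{for all }y\in\mathcal{Y}_n,\ z\in E_n.
\end{equation}
For $y=x_{m,n}$ this holds because $E_n\subseteq F_n$. In the other cases, by Lemma~\ref{l:round}(1), $y$ or $y^*$ has the form $1+\sum_\omega(\varphi_\omega(d_\omega)-1)\otimes f'_\omega$. Here the $f'_\omega$ are orthogonal projections in the $k_n$th copy of $\Oi$, $\varphi_\omega\in\Theta_n$, and $d_\omega$ lies on one of the paths $u^{m,n}$. Since $z\in\A_{k_n-1}+\C1$, we get $\|[y,z]\|=\max_\omega\|[d_\omega,\varphi_\omega^{-1}(z)]\|\le\delta_n$.

\emph{Step 4: Passing to the limit.} Fix $\nu\in\{1,2\}$, and let $n$ run through $\nu,\nu+2,\dots$. Suppose that $y_n\in\mathcal{Y}_n$, and let $Y_n$ be the product of $y_\nu,y_{\nu+2},\dots,y_n$, either always in increasing or always in decreasing order. For $j\le n$, \eqref{eq:central} gives
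$$\|\Ad Y_n(a_j)-\Ad Y_{n-2}(a_j)\|\le(2n+1)\delta_n,$$
and likewise for the adjoints. Hence $\Ad Y_n$ converges in $\Aut(\A)$. In particular we may define
$$\theta_\nu=\lim_n\Ad(v_\nu v_{\nu+2}\cdots v_n).$$

Now fix $m$. Let $X_n$ be the product of $x_{m,\nu},x_{m,\nu+2},\dots,x_{m,n}$, in increasing order if $\nu=1$ and in decreasing order if $\nu=2$. Put $\xi_\nu=\lim_n\Ad X_n$. For any $r\ge m$, let $\rho_r$ be the endpoint of $u^{m,r}$. Then $\rho_m=\alpha_m$ and $\rho_r\to\id$. By \eqref{eq:cut}, $\rho_r=\Ad(x_{m,r})\rho_{r+1}$ for odd $r$ and $\rho_r=\rho_{r+1}\Ad(x_{m,r})$ for even $r$. It follows that
\begin{equation}\label{eq:two}
\alpha_m=\xi_1\xi_2.
\end{equation}

For $\iota=(m,i)$, let $\gamma$ and $\sigma$ be the products of $\gamma_{\iota,n}$ and of $\sigma_{\iota,n}$, respectively, over all $n$ of the parity of $\nu$. They lie in $\Gamma_m$. Let $\beta_{\nu,i}$ be the corresponding automorphism \eqref{eq:word}. Since $v_n\in U(\A_{k_n})$, we have $\gamma(v_n)=y_{m,n,2i-1}$ and $\gamma\sigma(v_n^*)=y_{m,n,2i}$. Writing $\beta_{\nu,i}=(\gamma\theta_\nu\gamma^{-1})\bigl((\gamma\sigma)\theta_\nu^{-1}(\gamma\sigma)^{-1}\bigr)$, we obtain
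$$\beta_{\nu,1}\beta_{\nu,2}=\lim_n\Ad P_n,\qquad P_n=Y_{n,1}Y_{n,2}Y_{n,3}Y_{n,4},$$
where $Y_{n,j}$ is the product of $y_{m,\nu,j},y_{m,\nu+2,j},\dots,y_{m,n,j}$, in increasing order for odd $j$ and in decreasing order for even $j$.

In $P_n$, move the four factors from round $n$ to the right end without changing their order. Each passes at most $4n$ elements of $E_n$. So \eqref{eq:prod} and \eqref{eq:central} give
$$\|P_n-P_{n-2}\,x_{m,n}\|\le(16n+2)\delta_n,\qquad\|X_n-X_{n-2}\,x_{m,n}\|\le n\delta_n,$$
where empty products are $1$. Hence $\|P_nX_n^*-P_{n-2}X_{n-2}^*\|\le19n\delta_n$. Moreover, $P_n=X_n=1$ for $n<m$. Thus $P_nX_n^*$ converges in norm to a unitary $w_{m,\nu}\in U(\A)$ with
$$\|w_{m,\nu}-1\|\le\sum_{n\ge m}19n2^{-n},\qquad\beta_{\nu,1}\beta_{\nu,2}=\Ad(w_{m,\nu})\,\xi_\nu.$$
Put $w_m=w_{m,1}\,\xi_1(w_{m,2})$. Then $\|w_m-1\|\to0$, and by \eqref{eq:two}, $\beta_{1,1}\beta_{1,2}\beta_{2,1}\beta_{2,2}=\Ad(w_m)\circ\alpha_m$.
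\end{proof}

\section{Continuity theorem}

In this section we combine the preceding results. Nuclearity, simplicity and the UCT are not needed.

\begin{propo}\label{p:general}
There is $c\in\N$ with the following property. If $\A$ is a separable $\Oi$-stable $C^*$-algebra and $W\subseteq\Aut(\A)$ is large, then $W^c$ contains some $V(F,\delta)$.
\end{propo}

\begin{proof}
Let $c=24c_1+2c_2$, and suppose that $S=\Aut(\A)\setminus W^c$ meets every $V(F,\delta)$. Let $\theta_1,\theta_2$, $(\alpha_m)$ and $(w_m)$ be given by Theorem~\ref{t:factor}.

The sets $W$, $\theta_1^{-1}W\theta_1$ and $\theta_2^{-1}W\theta_2$ are large. Pull their squares back to $\Aut(\Oi)^\N\rtimes\Sym(\N)$ and apply Lemmas~\ref{l:large}(1) and~\ref{l:wreath}. This shows that for large $m$ the groups $\Gamma_m$, $\theta_1\Gamma_m\theta_1^{-1}$ and $\theta_2\Gamma_m\theta_2^{-1}$ are contained in $W^{2c_1}$. An automorphism \eqref{eq:word} is a product of three elements of these groups, so it lies in $W^{6c_1}$.

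The algebra $\mathcal{M}(\A)$ contains a unital copy of $\Oi$. Applying Lemma~\ref{l:large}(1) and Proposition~\ref{p:unitary} to $\Ad\colon U(\mathcal{M}(\A))\to\Aut(\A)$, we get $\Ad(w_m^*)\in W^{2c_2}$ for large $m$. Therefore $\alpha_m\in W^c$ for large $m$, which contradicts $\alpha_m\in S$.
\end{proof}

\begin{theor}\label{thm:main}
Let $\A$ be a separable $\Oi$-stable $C^*$-algebra such that $\AInn(\A)$ has countable index in $\Aut(\A)$. Then $\Aut(\A)$ is Steinhaus. Consequently, every group homomorphism from $\Aut(\A)$ into a separable topological group is continuous.
\end{theor}

\begin{proof}
Combine Proposition~\ref{p:general}, Lemma~\ref{l:paths}(2) and Lemma~\ref{l:large}(2).
\end{proof}

\begin{corol}\label{c:main}
Let $\A$ be as in Theorem~\ref{thm:main}.
\begin{enumerate}
\item Pointwise norm convergence is the only Polish group topology on $\Aut(\A)$.
\item The identity component of $\Aut(\A)$ is $\AInn(\A)=\CInn_0(\A)$.
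\item A subgroup of $\Aut(\A)$ has countable index if and only if it contains $\CInn_0(\A)$.
\end{enumerate}
\end{corol}

\begin{proof}
(1) The identity map into any other Polish group topology is continuous, and a continuous bijective homomorphism of Polish groups is a homeomorphism.

(2) The subgroup $\AInn(\A)$ is path connected and contains $\Inn_0(\A)$ as a dense subset. By Lemma~\ref{l:paths}(2) it is open, and hence closed.

(3) A subgroup $L$ of countable index is large and satisfies $L^c=L$. So it is open and contains the identity component. The converse follows from (2) and the hypothesis.
\end{proof}

\begin{remar}
The hypothesis on the index cannot be omitted. Let $\A$ be the stable UCT Kirchberg algebra with $K_0(\A)=\Z[1/p]/\Z$ and $K_1(\A)=0$, for a prime $p$. By the Kirchberg-Phillips theorem (see \cite{rordam}), $\Aut(\A)$ maps continuously onto the group $\Aut(K_0(\A))$ of $p$-adic units, and this map is open since both groups are Polish. The $p$-adic units form a compact abelian group with an element of infinite order. They therefore admit a nonzero homomorphism into the discrete group $\mathbb{Q}$, which cannot be continuous. The induced homomorphism on $\Aut(\A)$ is not continuous either.
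\end{remar}

\section{Inner automorphisms and Lie isomorphisms}

In this section we describe how $\Inn_0(\A)$ sits in $\Aut(\A)$, and we show that its Lie algebra determines $\A$.

\begin{assumption}
In this section $\A$ and $\B$ are unital $C^*$-algebras with finitely many ideals, each containing two isometries with orthogonal ranges. We fix mutually orthogonal full projections $e_1,e_2,e_3\in\A$ with sum $1$, and put $\A_{ij}=e_i\A e_j$.
\end{assumption}

The centres $Z(\A)$ and $Z(\B)$ are finite dimensional. Fullness will be used in two ways: $\A_{il}$ is the linear span of $\A_{ij}\A_{jl}$, and a central element which annihilates a full projection is zero.

\begin{lemma}\label{l:dense}
If the closure of a normal subgroup $N\subseteq\Aut(\A)$ contains $\Inn_0(\A)$, then $N$ contains $\Inn_0(\A)$.
\end{lemma}

\begin{proof}
The set $L=\{u\in U_0(\A):\Ad u\in N\}$ is a normal subgroup of $U_0(\A)$. It contains $u\beta(u^*)$ for all $u\in U_0(\A)$ and $\beta\in N$. Letting $\beta$ tend to $\Ad v$, we see that the norm closure of $L$ contains $uvu^*v^*$ for all $u,v\in U_0(\A)$. By Lemma~\ref{l:comm} these elements generate $U_0(\A)$, so $L$ is dense. Hence $T_v$ is surjective for some $v\in L^4$. By Lemma~\ref{l:comm}(2), $L$ is open, and so $L=U_0(\A)$.
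\end{proof}

\begin{lemma}\label{l:lieideal}
\begin{enumerate}
\item A Lie ideal of $\A$ which contains some $e_i$, or which contains $\A_{ij}$ for all $i\ne j$, equals $\A$.
\item If a bounded linear bijection $\beta\colon\A\to\A$ preserves the Jordan product $xy+yx$ and commutes with $\Inn_0(\A)$, then $\beta=\id$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A Lie ideal containing $e_1$ contains $\A_{1j}$ and $\A_{j1}$ for $j=2,3$, and hence also $\A_{23}$ and $\A_{32}$. So it suffices to treat the second case. The spaces $\A_{ij}$, $i\neq j$, generate $\A$ as an algebra. The identity $[a,xy]=[ax,y]+[ya,x]$ then shows that the Lie ideal contains all commutators, and these span $\A$ by Lemma~\ref{l:comm}.

(2) Differentiation gives $\beta([x,y])=[x,\beta(y)]$ for all $x,y$. For $i\ne j$ the space $\A_{ij}$ is a joint eigenspace of $\ad e_i$ and $\ad e_j$, so $\beta(\A_{ij})=\A_{ij}$. Let $i,j,l$ be distinct, $x\in\A_{ij}$ and $y\in\A_{jl}$. Then $xy=[x,y]=xy+yx$, so $x\beta(y)=\beta(xy)=\beta(x)\beta(y)$. Thus $(\beta(x)-x)\A_{jl}=0$, and $\beta(x)=x$. The fixed points of $\beta$ form a Lie ideal, so (1) applies.
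\end{proof}

\begin{defin}
For a central projection $z\in\B$, let $\B^z=z\B\oplus((1-z)\B)^{\mathrm{op}}$, which equals $\B$ as a vector space. A map $\chi\colon\A\to\B$ is the \textbf{sum of an isomorphism and an anti-isomorphism} if it is a $*$-isomorphism onto $\B^z$ for some $z$.
\end{defin}

The second half of the next proof is Martindale's argument with three idempotents (\cite{martindale}). We give the details because our algebras need not be prime.

\begin{propo}\label{p:lie}
Let $\psi\colon\A/Z(\A)\to\B/Z(\B)$ be an isomorphism of complex Lie algebras which preserves adjoints. Then there is a sum $\chi\colon\A\to\B$ of an isomorphism and an anti-isomorphism such that $\chi\circ\ad(x)\circ\chi^{-1}=\ad(\psi(x))$ for all $x\in\A$.
\end{propo}

\begin{proof}
Fix $i$ and let $h\in\B$ be a self-adjoint lift of $\psi(e_i)$. Since $(\ad e_i)^3=\ad e_i$, the map $(\ad h)^3-\ad h$ has central values, and so $(\ad h)^4=(\ad h)^2$. Let $\pi$ be an irreducible representation of $\B$. By weak density, $\ad\pi(h)$ satisfies the same identity on all bounded operators. Hence any two points of the spectrum of $\pi(h)$ differ by $0$ or $\pm1$. Since $\pi^{-1}(\C1)$ is a proper Lie ideal containing $Z(\B)$, Lemma~\ref{l:lieideal}(1) shows that $\pi(h)$ is not a scalar. So its spectrum is $\{\lambda_\pi,\lambda_\pi+1\}$ for some real $\lambda_\pi$.

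If $\ker\pi\subseteq\ker\pi'$, the spectrum of $\pi'(h)$ is contained in that of $\pi(h)$, so $\lambda_\pi=\lambda_{\pi'}$. Thus $\lambda$ is locally constant on the finite space $\Prim(\B)$, and it defines a central element by the Dauns-Hofmann theorem. Subtracting this element from $h$, we obtain a projection $f_i$ lifting $\psi(e_i)$ such that $f_i$ and $1-f_i$ are full.

The commutator $[f_i,f_j]$ is central and $f_i[f_i,f_j]f_i=0$, so the $f_i$ commute. Their sum is central, and equals $1$ or $2$ in each irreducible representation. Hence $f_1+f_2+f_3=z+2(1-z)$ for a central projection $z$. Replace $\B$ by $\B^z$, $\psi$ by $(2z-1)\psi$, and $f_i$ by $zf_i+(1-z)(1-f_i)$. The operators $\ad(\psi(x))$ are unchanged, and now the $f_i$ are mutually orthogonal full projections with sum $1$. Put $\B_{ij}=f_i\B f_j$. It remains to lift $\psi$ to a $*$-isomorphism.

We claim that for $x\in\A_{ij}$ the class $\psi(x)$ has a lift $\chi(x)\in\B_{ij}$. Such a lift is unique, since $\B_{ij}\cap Z(\B)=0$. Let $b$ be any lift. If $i\ne j$, then $x=[[e_i,x],e_j]=[e_i,x]$. So $f_ibf_j+f_jbf_i$ and $f_ibf_j-f_jbf_i$ are lifts, and so is their mean $f_ibf_j$. The same argument for $\psi^{-1}$ shows that $\chi(\A_{ij})=\B_{ij}$. Now let $i=j$, say $i=1$. Each $[b,f_l]$ is central, and hence zero as above. Then $[b,\B_{23}]\subseteq\B_{23}\cap Z(\B)=0$, and likewise $[b,\B_{32}]=0$. So $(1-f_1)b$ is central in the full corner $(1-f_1)\B(1-f_1)$, whose centre is $(1-f_1)Z(\B)$. Subtracting a central element from $b$ gives a lift in $\B_{11}$. This proves the claim.

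We obtain a linear lift $\chi\colon\A\to\B$ of $\psi$. It preserves adjoints by uniqueness, and it is bijective by symmetry. Let $x\in\A_{ij}$ and $y\in\A_{jl}$. The element
$$\chi(xy)-\chi(x)\chi(y)-\chi(yx)+\chi(y)\chi(x)$$
is central. If $i\ne l$, its last two terms vanish and it lies in $\B_{il}$, so it is zero. If $i=l\ne j$, it lies in $\B_{ii}+\B_{jj}$, so it is again zero, and we may take its component in $\B_{ii}$. In both cases $\chi(xy)=\chi(x)\chi(y)$. If $i=j=l$, the first case gives $\chi(xy)\chi(w)=\chi(xyw)=\chi(x)\chi(y)\chi(w)$ for $w\in\A_{ik}$, $k\ne i$, and fullness gives $\chi(xy)=\chi(x)\chi(y)$. All other products of corners vanish on both sides, so $\chi$ is multiplicative.
\end{proof}

\section{Applications to Cuntz-Krieger algebras}

In this section we specialize to nuclear algebras with finitely many ideals. The only input from classification is the following form of Kirchberg's uniqueness theorem (\cite[Hauptsatz~4.2]{kirchberg}, \cite[Theorem~F]{gabe}).

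\begin{theor}[Kirchberg]\label{t:kirchberg}
Let $\A$ be a separable, nuclear, $\Oi$-stable $C^*$-algebra with finitely many ideals which is unital or stable, and let $X=\Prim(\A)$. Suppose that $\alpha\in\Aut(\A)$ leaves every ideal invariant and has the class of the identity in $\kk(X;\A,\A)$. Then $\alpha=\lim_{t\to\infty}\Ad u_t$ for a norm-continuous path $(u_t)_{t\geq0}$ in $U(\A)$.
\end{theor}

Let $\Aut_1(\A)$ be the group of all such $\alpha$. We have $\Ad(u_0^*)\alpha\in\AInn(\A)$, and $U(\A)/U_0(\A)$ is countable. Therefore
\begin{equation}\label{eq:cosets}
\Aut_1(\A)\text{ is covered by countably many left cosets of }\AInn(\A).
\end{equation}

\subsection{Automatic continuity}

\begin{corol}\label{c:ck}
Let $\A$ be as in Theorem~\ref{t:kirchberg}, and assume that its simple subquotients satisfy the UCT and have finitely generated $K$-theory. Then every homomorphism from $\Aut(\A)$ into a separable topological group is continuous, and the conclusions of Corollary~\ref{c:main} hold.
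\end{corol}

\begin{proof}
The automorphisms leaving every ideal invariant form a subgroup of finite index. By \eqref{eq:cosets} and Theorem~\ref{thm:main}, it suffices to show that $\kk(X;\A,\A)$ is countable. We use \cite[Sections~3 and~4]{mn}. Since $\A$ is nuclear, it is built by finitely many semi-split extensions over $X$ from the algebras $i_x(\A(x))$, that is, from the simple subquotients $\A(x)$ placed at the points $x\in X$. Moreover,
$$\kk_*(X;i_x(\A(x)),\A)\cong\kk_*(\A(x),\A(U_x)),$$
where $U_x$ is the smallest open set containing $x$. These groups are countable by the UCT, and the six term exact sequences in the first variable finish the proof.
\end{proof}

\begin{remar}
Kirchberg algebras are $\Oi$-stable (see \cite{rordam}), and $\Oi$-stability passes to extensions (\cite[Theorem~4.3]{tw}). So Corollary~\ref{c:ck} covers the following algebras and their stabilizations:
\begin{itemize}
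\item all purely infinite Cuntz-Krieger algebras, that is, those satisfying condition (II) of \cite{cuntzII};
\item all unital purely infinite graph algebras;
\item all UCT Kirchberg algebras with finitely generated $K$-theory.
\end{itemize}
When $\A$ is stable, $U(\mathcal{M}(\A))$ is connected (\cite{ch}). Then Corollary~\ref{c:main}(2) shows that $\CInn_0(\A)$ coincides with the groups $\CInn_h(\A)$ and $\CInn(\A)$ of \cite[Section~6]{err}. Hence, for the extensions $e$ treated there, every homomorphism from $\Aut(\A)$ to a countable group factors uniquely through $\Aut_{\Lambda^{\mathrm{red}}}(\underline{K}_{\mathcal{E}}^{\mathrm{red}}(e))$.
\end{remar}

\subsection{Isomorphisms between automorphism groups}

Since Proposition~\ref{p:general} has no hypothesis on the index, the next theorem needs no assumption on $K$-theory.

\begin{theor}\label{t:rigid}
Let $\A$ and $\B$ be unital, separable, nuclear, $\Oi$-stable $C^*$-algebras with finitely many ideals, and let $\Phi\colon\Aut(\A)\to\Aut(\B)$ be an isomorphism of abstract groups. Then there is a unique sum $\chi\colon\A\to\B$ of an isomorphism and an anti-isomorphism such that
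$$\Phi(\alpha)=\chi\circ\alpha\circ\chi^{-1}\qquad\text{for all }\alpha\in\Aut(\A).$$
\end{theor}

\begin{proof}
A large subset of $U_0(\A)$ is large in $U(\A)$, so $U_0(\A)$ is Steinhaus by Proposition~\ref{p:unitary}. Being connected, it has no proper subgroup of countable index.

\emph{Claim 1:} $\Phi(\Inn_0(\A))\subseteq\AInn(\B)$.

The homomorphism $u\mapsto\Phi(\Ad u)$ is continuous on $U_0(\A)$, so its image is path connected. The stabilizer of an ideal of $\B$ is closed and of finite index, and hence open. So the image consists of automorphisms which are homotopic to the identity through automorphisms leaving every ideal invariant. It therefore lies in $\Aut_1(\B)$. By \eqref{eq:cosets}, the preimage of $\AInn(\B)$ has countable index in $U_0(\A)$, so it is all of $U_0(\A)$.

\emph{Claim 2:} $\Phi(\Inn_0(\A))=\Inn_0(\B)$.

Let $N=\Phi^{-1}(\Inn_0(\B))$, and let $O$ be a neighbourhood of the identity in $\Aut(\A)$. By Lemma~\ref{l:large}(2) and Proposition~\ref{p:general}, we have $\Phi^{-1}(V(F,\delta))\subseteq O$ for some $V(F,\delta)\subseteq\Aut(\B)$. Claim~1 and Lemma~\ref{l:paths}(1) now give
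$$\Inn_0(\A)\subseteq\Phi^{-1}\bigl(\Inn_0(\B)V(F,\delta)\bigr)\subseteq NO.$$
So the closure of the normal subgroup $N$ contains $\Inn_0(\A)$. By Lemma~\ref{l:dense}, $\Inn_0(\A)\subseteq N$. The reverse inclusion follows by symmetry.

Thus $\Phi$ induces an isomorphism $U_0(\A)/U(Z(\A))\to U_0(\B)/U(Z(\B))$ between separable Banach-Lie groups. It is continuous in both directions, because $U_0(\A)$ and $U_0(\B)$ are Steinhaus. Continuous homomorphisms of real Banach-Lie groups are analytic (\cite[Chapter~III, \S8]{bourbaki}). The complexified derivative is an isomorphism $\psi$ as in Proposition~\ref{p:lie}, and $\Phi(\exp\ad x)=\exp\ad\psi(x)$ for skew-adjoint $x\in\A$. That proposition gives $\chi$ such that $\Phi(\eta)=\chi\eta\chi^{-1}$ for all $\eta\in\Inn_0(\A)$.

Let $\alpha\in\Aut(\A)$ and put $\alpha'=\chi^{-1}\Phi(\alpha)\chi$. For $\eta\in\Inn_0(\A)$,
$$\alpha'\eta(\alpha')^{-1}=\chi^{-1}\Phi(\alpha\eta\alpha^{-1})\chi=\alpha\eta\alpha^{-1}.$$
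So $\alpha^{-1}\alpha'$ commutes with $\Inn_0(\A)$. It preserves the Jordan product, and so $\alpha'=\alpha$ by Lemma~\ref{l:lieideal}(2). The same lemma shows that $\chi$ is unique.
\end{proof}

\begin{corol}
Let $\mathcal{O}_A$ and $\mathcal{O}_B$ be Cuntz-Krieger algebras satisfying condition (II).
\begin{enumerate}
\item The groups $\Aut(\mathcal{O}_A)$ and $\Aut(\mathcal{O}_B)$ are abstractly isomorphic if and only if $\mathcal{O}_A\cong\mathcal{O}_B$.
\item If $\mathcal{O}_A$ is simple, then the outer automorphism group of the abstract group $\Aut(\mathcal{O}_A)$ has order two.
\end{enumerate}
\end{corol}

\begin{proof}
Sending each generator $s_i$ to $s_i^*$ defines an anti-automorphism of a Cuntz-Krieger algebra. It fixes the projections $s_is_i^*$. Under condition (II) every ideal is generated by some of these projections (\cite{cuntzII}), and is therefore invariant. Hence $(\mathcal{O}_B)^z\cong\mathcal{O}_B$ for every central projection $z$, and (1) follows from Theorem~\ref{t:rigid}.

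If $\mathcal{O}_A$ is simple, the theorem identifies the automorphisms of $\Aut(\mathcal{O}_A)$ with the automorphisms and anti-automorphisms of $\mathcal{O}_A$. The inner ones correspond to the automorphisms, and anti-automorphisms exist. This gives (2).
\end{proof}

\begin{thebibliography}{99}
\bibitem{abg} A.~Al-Rawashdeh, A.~Booth, and T.~Giordano, \emph{Unitary groups as a complete invariant}, J. Funct. Anal. \textbf{262} (2012).
\bibitem{bbm} I.~Ben Yaacov, A.~Berenstein, and J.~Melleray, \emph{Polish topometric groups}, Trans. Amer. Math. Soc. \textbf{365} (2013).
\bibitem{bm} R.~Bentmann and R.~Meyer, \emph{A more general method to classify up to equivariant KK-equivalence}, Doc. Math. \textbf{22} (2017).
\bibitem{bourbaki} N.~Bourbaki, \emph{Lie groups and Lie algebras, Chapters 1--3}, Springer, 1989.
\bibitem{cr} A.~Chand and L.~Robert, \emph{Simplicity, bounded normal generation, and automatic continuity of groups of unitaries}, Adv. Math. \textbf{415} (2023).
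\bibitem{cuntzK} J.~Cuntz, \emph{$K$-theory for certain $C^*$-algebras}, Ann. of Math. \textbf{113} (1981).
\bibitem{cuntzII} J.~Cuntz, \emph{A class of $C^*$-algebras and topological Markov chains II}, Invent. Math. \textbf{63} (1981).
\bibitem{ch} J.~Cuntz and N.~Higson, \emph{Kuiper's theorem for Hilbert modules}, Contemp. Math. \textbf{62} (1987).
\bibitem{dnt} J.~D. Dixon, P.~M. Neumann, and S.~Thomas, \emph{Subgroups of small index in infinite symmetric groups}, Bull. London Math. Soc. \textbf{18} (1986).
\bibitem{err} S.~Eilers, G.~Restorff, and E.~Ruiz, \emph{Automorphisms of Cuntz-Krieger algebras}, J. Noncommut. Geom. \textbf{12} (2018).
\bibitem{errs} S.~Eilers, G.~Restorff, E.~Ruiz, and A.~P.~W. S\o rensen, \emph{The complete classification of unital graph $C^*$-algebras: geometric and strong}, Duke Math. J. \textbf{170} (2021).
\bibitem{er} G.~A. Elliott and M.~R\o rdam, \emph{The automorphism group of the irrational rotation $C^*$-algebra}, Comm. Math. Phys. \textbf{155} (1993).
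\bibitem{gabe} J.~Gabe, \emph{Classification of $\Oi$-stable $C^*$-algebras}, Mem. Amer. Math. Soc. \textbf{293} (2024).
\bibitem{galvin} F.~Galvin, \emph{Generating countable sets of permutations}, J. London Math. Soc. \textbf{51} (1995).
\bibitem{graves} L.~M. Graves, \emph{Some mapping theorems}, Duke Math. J. \textbf{17} (1950).
\bibitem{kallman} R.~R. Kallman, \emph{Every reasonably sized matrix group is a subgroup of $S_\infty$}, Fund. Math. \textbf{164} (2000).
\bibitem{kechris} A.~S. Kechris, \emph{Classical descriptive set theory}, Springer, 1995.
\bibitem{kr} A.~S. Kechris and C.~Rosendal, \emph{Turbulence, amalgamation, and generic automorphisms of homogeneous structures}, Proc. London Math. Soc. \textbf{94} (2007).
\bibitem{klp} D.~Kerr, M.~Lupini, and N.~C. Phillips, \emph{Borel complexity and automorphisms of $C^*$-algebras}, J. Funct. Anal. \textbf{268} (2015).
\bibitem{kirchberg} E.~Kirchberg, \emph{Das nicht-kommutative Michael-Auswahlprinzip und die Klassifikation nicht-einfacher Algebren}, in: $C^*$-algebras (M\"unster, 1999), Springer, 2000.
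\bibitem{mann} K.~Mann, \emph{Automatic continuity for homeomorphism groups and applications}, Geom. Topol. \textbf{20} (2016).
\bibitem{martindale} W.~S. Martindale III, \emph{Lie isomorphisms of primitive rings}, Proc. Amer. Math. Soc. \textbf{14} (1963).
\bibitem{ms} K.~Matsumoto and T.~Sogabe, \emph{On the homotopy groups of the automorphism groups of Cuntz-Krieger algebras}, J. Noncommut. Geom.
\bibitem{mn} R.~Meyer and R.~Nest, \emph{$C^*$-algebras over topological spaces: the bootstrap class}, M\"unster J. Math. \textbf{2} (2009).
\bibitem{phillips} N.~C. Phillips, \emph{Real rank and exponential length of tensor products with $\Oi$}, J. Operator Theory \textbf{47} (2002).
\bibitem{pop} C.~Pop, \emph{Finite sums of commutators}, Proc. Amer. Math. Soc. \textbf{130} (2002).
\bibitem{rordam} M.~R\o rdam, \emph{Classification of nuclear, simple $C^*$-algebras}, Encyclopaedia Math. Sci. \textbf{126}, Springer, 2002.
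\bibitem{rs} C.~Rosendal and S.~Solecki, \emph{Automatic continuity of homomorphisms and fixed points on metric compacta}, Israel J. Math. \textbf{162} (2007).
\bibitem{tw} A.~S. Toms and W.~Winter, \emph{Strongly self-absorbing $C^*$-algebras}, Trans. Amer. Math. Soc. \textbf{359} (2007).
\bibitem{tsankov} T.~Tsankov, \emph{Automatic continuity for the unitary group}, Proc. Amer. Math. Soc. \textbf{141} (2013).
\bibitem{whittaker} J.~V. Whittaker, \emph{On isomorphic groups and homeomorphic spaces}, Ann. of Math. \textbf{78} (1963).
\end{thebibliography}

\end{document}
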